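\documentclass[]{article}
\usepackage{amssymb, amsmath}
\title{Groups quasi-isometric to free solvable groups\\ are elementary amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\newtheorem{rem}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

Quasi-isometries preserve amenability and virtual nilpotence, but not virtual
solvability. Dyubina \cite{D} found a group quasi-isometric to $\z\wr\z$ which is
neither virtually solvable nor virtually torsion-free. Her group is still
elementary amenable, that is, it is built from finite and abelian groups by
extensions and directed unions. One may ask whether this holds for every group
quasi-isometric to a solvable group. The published positive results known to me
concern solvable groups of finite Hirsch length: nilpotent groups \cite{Gr},
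solvable Baumslag--Solitar groups \cite{FM}, polycyclic groups \cite{EFW},
\cite{O}, and lamplighter groups with finite lamps \cite{EFW}, \cite{GT}.

Here we give a positive answer for all free solvable groups, of any rank and any
derived length. The answer is also positive for $\z\wr\z$ and for the iterated
wreath products $\z\wr(\z\wr(\dots\wr\z))$ (Theorem 1). For no non-abelian free
solvable group can the conclusion be improved to virtual solvability (Remark 1).
The question for an arbitrary solvable group is not settled here.

The geometric step is Proposition 1. It implies that if $F$ is free and
$R\ne 1$ is a normal subgroup of infinite index, then the quasi-isometry class of
$F/[R,R]$ determines that of $F/R$. The closest earlier results, due to Bensaid,
Genevois and Tessera \cite{BGT} and to Dumoncel \cite{Du}, compare two wreath
products. They assume that the base group is hard to separate coarsely, which
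excludes $\z\wr\z^r$. We make no such assumption. Instead we study planes in
asymptotic cones, a method that goes back to \cite{KL}. The step from geometry to
algebra uses the theory of amenable approximate subgroups \cite{Ma}.

Word metrics are left invariant and are denoted by $d$; we put $|u|=d(1,u)$.
A map $f$ is a {\it $K$-quasi-isometry} ($K\ge1$ an integer) if
$$
K^{-1}d(u,v)-K\le d(f(u),f(v))\le Kd(u,v)+K
$$
and there is a map $g$ in the opposite direction, satisfying the same
inequalities, such that $fg$ and $gf$ move points by at most $K$.
In wreath products we write the lamp group first, unlike \cite{D}.

\medskip\noindent{\bf Definition.}
Let $B$ be an infinite finitely generated group. An element of $W=\z^m\wr B$ is a
pair $u=(c_u,p(u))$, where $c_u:B\to\z^m$ has finite support and $p(u)\in B$. The
product is
$$
(c,x)(c',x')=(c+c'(x^{-1}\,\cdot\,),\,xx').
$$
We call $c_u$ the {\it lamps} and $p(u)$ the {\it cursor} of $u$.
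A {\it lamp extension} of $B$ is a finitely generated undistorted subgroup
$G\le \z^m\wr B$, for some $m$, such that $p:G\to B$ is onto and has a nontrivial
kernel. A group $G_k$ is a {\it tower of height $k$} if there are groups
$G_1,\dots,G_k$ such that $G_1$ is finitely generated, infinite and virtually
nilpotent, and each $G_j$, $j\ge2$, is a lamp extension of $G_{j-1}$.
\medskip

The group $\z^m\wr B$ itself is a lamp extension of $B$. Let $F$ be free of rank
$m$ and let $R\ne1$ be a normal subgroup of infinite index. The Magnus embedding
$F/[R,R]\to\z^m\wr (F/R)$ is a quasi-isometric embedding \cite{V}, \cite{S}, so
$F/[R,R]$ is a lamp extension of $F/R$. Hence a free solvable group of rank at
least 2 and derived length $k$ is a tower of height $k$. The iterated wreath
products above are towers as well.

Let $G$ be a lamp extension of $B$ and let $N=\ker p$; this subgroup is abelian.
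Fix a finite symmetric generating set $S$ of $G$ and generate $B$ by $p(S)$. Let
$d_W$ be the word metric on $W$ in which one step either moves the cursor by an
element of $p(S)$, or changes one coordinate of the lamp at the cursor by $\pm1$.
Fix an integer $C\ge 1$ with $C^{-1}d\le d_W\le Cd$ on $G$. We shall use four
elementary facts.

\begin{enumerate}
\item[(a)] The map $p$ is 1-Lipschitz. For $u\in G$ and $x\in B$ there is
$v\in G$ with $p(v)=x$ and $d(u,v)=d(p(u),x)$.

\item[(b)] There is $r_0$ such that, for $u,v\in G$, the lamps $c_u$ and $c_v$
agree outside the ball of radius $d(u,v)+r_0$ about $p(u)$.

\item[(c)] We have $d_W(u,v)\ge\|c_u-c_v\|_1$. Fix $a\in N\setminus\{1\}$ and a
conjugate $b$ of $a$ whose support is disjoint from that of $a$. Then
$|a^q|\ge |q|/C$, and $\langle a,b\rangle\cong\z^2$ is undistorted in $G$.

\item[(d)] For $Z\subset B$ let $u|_Z\in W$ be obtained from $u$ by erasing the
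lamps outside $Z$. The map $u\mapsto u|_Z$ is 1-Lipschitz for $d_W$. If
$c_u=c_v$ outside $Z$, then $d_W(u|_Z,v|_Z)=d_W(u,v)$. If $c_u=c_v$ on $Z$, then
$d_W(u|_Z,v|_Z)=d(p(u),p(v))$.
\end{enumerate}
By (d), if $c_u=c_v$ outside $Z$ and $c_{u'}=c_{v'}$ on $Z$, then
\begin{equation}\label{carry}
d_W(u,v)\le d_W(u,u')+d(p(u'),p(v'))+d_W(v',v).
\end{equation}

Fix a non-principal ultrafilter $\omega$ and scales $s_n\to\infty$. Let $G_\omega$
and $B_\omega$ be the asymptotic cones based at the identity, and let
$P:G_\omega\to B_\omega$ be induced by $p$. Take $z=(z_n)\in B_\omega$ and points
$\xi=(\xi_n)$, $\eta=(\eta_n)$ of $G_\omega\setminus P^{-1}(z)$. Write
$\xi\sim_z\eta$ if, for some $r>0$ and $\omega$-almost all $n$, the lamps of
$\xi_n$ and $\eta_n$ agree on the ball of radius $rs_n$ about $z_n$. By (b) this
equivalence relation does not depend on the representatives, and
\begin{equation}\label{near}
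d(\xi,\eta)<d(P\xi,z)\quad\Longrightarrow\quad \xi\sim_z\eta .
\end{equation}
So its classes are open, and any connected subset of
$G_\omega\setminus P^{-1}(z)$ lies in one class.

Inequality (\ref{carry}) passes to the cone as follows. Let $E\subset B_\omega$ be
finite, with $P\xi,P\eta\in E$ and $P\xi',P\eta'\notin E$. Suppose that
$\xi\sim_z\eta$ for all $z\notin E$, and $\xi'\sim_z\eta'$ for all $z\in E$. Then
\begin{equation}\label{conecarry}
d(\xi,\eta)\le C^2\bigl(d(\xi,\xi')+d(P\xi',P\eta')+d(\eta',\eta)\bigr).
\end{equation}
Indeed, choose $r>0$ so that, for almost all $n$, the lamps of $\xi'_n,\eta'_n$
agree on the union $Z_n$ of the balls of radius $rs_n$ about the points $z_n$,
$z\in E$. The lamps of $\xi_n,\eta_n$ agree outside $Z_n$ for almost all $n$.
Otherwise a sequence of sites of disagreement outside $Z_n$ would, by (b), define a
point $z\notin E$ with $\xi\not\sim_z\eta$. Now apply (\ref{carry}) with $Z=Z_n$.

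\begin{lemma}
Let $\gamma:\R^2\to G_\omega$ be a bi-Lipschitz embedding. Then one of the
following holds.
\begin{enumerate}
\item $\gamma$ is {\em vertical}: $P\gamma$ is constant.
\item $\gamma$ is {\em horizontal}: $P\gamma$ is a bi-Lipschitz embedding, and for
each $z\in B_\omega$ the set $\gamma(\R^2)\setminus P^{-1}(z)$ lies in one class
of $\sim_z$.
\end{enumerate}
\end{lemma}
{\bf Proof.}
Suppose that $P\gamma$ is not constant. Fix $z$, and let $U$ be a component of the
nonempty open set $\{t:P\gamma(t)\ne z\}$. Then $P\gamma=z$ on $\partial U$, and
$\gamma(U)$ lies in one class of $\sim_z$.

Let $t,t'$ belong to the same component of $\partial U$. By connectedness
$\gamma(t)\sim_y\gamma(t')$ for all $y\ne z$. Apply (\ref{conecarry}) with
$E=\{z\}$, $\xi=\gamma(t)$, $\eta=\gamma(t')$, and with $\xi',\eta'\in\gamma(U)$
tending to $\xi,\eta$. We get $\gamma(t)=\gamma(t')$, so $t=t'$.

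Thus the closed set $\partial U$ is totally disconnected, and therefore does not
separate the plane \cite[Theorem IV.4]{HW}. Hence $U\cup\partial U=\R^2$. This
means that $\{t:P\gamma(t)\ne z\}=U$ is connected and dense, which proves the
statement about $\sim_z$.

Now let $t,t'$ be arbitrary and put $E=\{P\gamma(t),P\gamma(t')\}$. The points
$\gamma(t),\gamma(t')$ are limits of points of $\gamma(\R^2)\setminus P^{-1}(E)$.
So (\ref{conecarry}) gives
$d(\gamma(t),\gamma(t'))\le C^2d(P\gamma(t),P\gamma(t'))$.

\medskip
In Lemmas 2--4, $G$ and $G'$ are lamp extensions of $B$ and $B'$, and
$f:G\to G'$ is a $K$-quasi-isometry. Primes mark the objects attached to $G'$, and
we take $C$ and $r_0$ to serve both groups. We put
$$
\beta=p'\circ f:G\to B'.
$$
All constants may depend on $K$, $G$, $G'$ and the choices made above, but not
on $f$.

\begin{lemma}
For each $\varepsilon>0$ there is $C_\varepsilon$ such that
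$$
d(\beta(u),\beta(v))\le\varepsilon\, d(u,v)+C_\varepsilon
\qquad\mbox{whenever } p(u)=p(v).
$$
\end{lemma}
{\bf Proof.}
Otherwise there are $K$-quasi-isometries $f_n$ and points $u_n,v_n$ with
$p(u_n)=p(v_n)$ and
$$
d(p'f_n(u_n),p'f_n(v_n))>\varepsilon\, d(u_n,v_n)+n.
$$
Then $s_n=d(u_n,v_n)\to\infty$. After left translations we may assume that
$u_n=1$ and $f_n(1)=1$. The maps $f_n$ induce a $K$-bi-Lipschitz bijection
$\Phi:G_\omega\to G'_\omega$.

For $t=(t_1,t_2)\in\R^2$ put
$k_n(t)=a^{\lfloor t_1s_n\rfloor}b^{\lfloor t_2s_n\rfloor}$. For a sequence
$w=(w_n)$ in $G$ with $|w_n|=O(s_n)$ put
$$
\gamma_w(t)=\Phi\bigl(\lim\nolimits_\omega w_nk_n(t)\bigr).
$$
By (c) this is a bi-Lipschitz plane in $G'_\omega$, so Lemma 1 applies to it. Call
$w$ and $w'$ {\it aligned} if $p(w_n)=p(w'_n)$ for all $n$. In this case
$w_n^{-1}w'_n\in N$ commutes with $k_n(t)$, so
$d(\gamma_w(t),\gamma_{w'}(t))$ is bounded independently of $t$.

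We claim that if $\gamma_w$ is vertical and $w'$ is aligned with $w$, then
$\gamma_{w'}$ is vertical and $P'\gamma_{w'}=P'\gamma_w$. Indeed, $P'\gamma_{w'}$
is bounded, hence constant by Lemma 1. Let $z,z'$ be the two constant values and
suppose that $z\ne z'$. By connectedness $\gamma_w(0)\sim_y\gamma_w(t)$ for
$y\ne z$, and $\gamma_{w'}(0)\sim_z\gamma_{w'}(t)$. Then (\ref{conecarry}) with
$E=\{z\}$ bounds $d(\gamma_w(0),\gamma_w(t))$ independently of $t$, which is
absurd. The claim follows.

The sequences $u=(1)$ and $v=(v_n)$ are aligned, and
$d(P'\gamma_u(0),P'\gamma_v(0))\ge\varepsilon$. By the claim, $\gamma_u$ is
horizontal.

Take any $w$ and put $w^t=(k_n(t)w_n)$. This sequence is aligned with $w$, and
\begin{equation}\label{wt}
d(\gamma_{w^t}(0),\gamma_u(t))\le K\lim\nolimits_\omega |w_n|/s_n .
\end{equation}
Since $\gamma_u$ is horizontal, $P'\gamma_{w^t}(0)$ tends to infinity with $t$. By
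the claim, $\gamma_w$ is not vertical. So all the planes $\gamma_w$ are
horizontal.

Fix $z\in B'_\omega$. Let $\lambda(w)$ be the class of $\sim_z$ which contains
$\gamma_w(\R^2)\setminus P'^{-1}(z)$. If $w,w'$ are aligned, then
$\gamma_w(t)\sim_z\gamma_{w'}(t)$ for large $t$ by (\ref{near}), so
$\lambda(w)=\lambda(w')$. Likewise (\ref{wt}) and (\ref{near}) give
$\lambda(w^t)=\lambda(u)$ for large $t$. Hence $\lambda(w)=\lambda(u)$ for all
$w$. Every point of $G'_\omega$ has the form $\gamma_w(0)$, so $\sim_z$ has only
one class.

This is false. As $B'$ is infinite, there is $\xi\in G'_\omega$ with
$P'\xi\ne z$. Choose $g_n\in G'$ with $p'(g_n)=z_n$ and $|g_n|=|z_n|$, and choose
$a'\in N'\setminus\{1\}$. The elements $\xi_n$ and $g_na'g_n^{-1}\xi_n$ have the
same cursor, and their lamps differ at a site within bounded distance of $z_n$. So
they define inequivalent points.

\begin{lemma}
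There is $l_0$ such that, if $h\in G$ and $|h|=|p(h)|=l\ge l_0$, then for all
$u\in G$
$$
d(\beta(u),\beta(uh))\ge \frac{l}{3K}.
$$
\end{lemma}
{\bf Proof.}
Let $\delta=d(\beta(u),\beta(uh))$, so that $\delta\le Kl+K$. By (a) there is
$w\in G'$ with $p'(w)=\beta(u)$ and $d(w,f(uh))=\delta$. Then
$d(w,f(u))\le 2K(l+1)$. Apply Lemma 2 to the quasi-inverse $g$ of $f$, with
$\varepsilon=1/(4K)$:
$$
d(pg(w),pgf(u))\le (l+1)/2+C_\varepsilon .
$$
Also $d(pgf(u),p(u))\le K$ and $d(pg(w),p(uh))\le K\delta+2K$. Therefore
$$
l=d(p(u),p(uh))\le K\delta+(l+1)/2+3K+C_\varepsilon ,
$$
and the lemma follows.

\medskip
Put $r_1=K|a|+K+r_0$. By (b), for every $u\in G$ the lamps of $f(u)$ and $f(ua)$
agree outside the ball of radius $r_1$ about $\beta(u)$.

\begin{lemma}
There is $C_1$ such that $d(\beta(u),\beta(ua^i))\le C_1$ for all $u\in G$ and
$i\in\z$.
\end{lemma}
{\bf Proof.}
For a large integer $l\ge l_0$ choose $h\in G$ with $|h|=|p(h)|=l$, and put
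$$
r=\frac{l}{20K},\qquad q=28C^3K^2l .
$$
The ratios $q/r$ and $l/r$ do not depend on $l$. So by Lemma 2 we can fix $l$ so
large that $r\ge2r_1$ and
\begin{equation}\label{small}
d(\beta(x),\beta(y))\le r/2\quad\mbox{if } p(x)=p(y)\mbox{ and }
d(x,y)\le q|a|+2l .
\end{equation}
Given $u$, define for $j\ge 0$
$$
u_j=ua^j,\qquad x_j=u_jh,\qquad y_j=x_ja^q,\qquad v_j=y_jh^{-1}.
$$
Since $a$ commutes with $ha^qh^{-1}$, we have $v_j=v_0a^j$. These points have the
following properties.
\begin{enumerate}
\item[(i)] $d(\beta(x_j),\beta(x_{j+1}))\le r$ and
$d(\beta(x_j),\beta(y_j))\le r$. This follows from (\ref{small}).
\item[(ii)] The lamps of $f(x_j)$ and $f(y_j)$ agree outside the ball of radius
$r$ about $\beta(x_j)$. To see this, apply (\ref{small}) to the points
$x_j,x_ja,\dots,x_ja^q$ and use $r_1\le r/2$.
\item[(iii)] $d(\beta(u_j),\beta(x_j))>6r$ and $d(\beta(v_j),\beta(y_j))>6r$. This
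follows from Lemma 3.
\end{enumerate}
Let $z=\beta(x_0)$, and let $Z$ be the ball of radius $r$ about $z$. We show that
$d(\beta(x_j),z)\le2r$ for all $j\ge0$.

Suppose not, and let $i$ be the first index with $d(\beta(x_i),z)>2r$. By (i), for
$j\le i$ the points $\beta(x_j)$ and $\beta(y_j)$ lie within $4r$ of $z$. By
(iii), the points $\beta(u_j)$ and $\beta(v_j)$ are then at distance more than $2r$
from $z$. So the steps from $u_j$ to $u_{j+1}$ and from $v_j$ to $v_{j+1}$, $j<i$,
do not change the lamps of the images on $Z$. Thus $f(u_0)$ and $f(u_i)$ have the
same lamps on $Z$, and so do $f(v_0)$ and $f(v_i)$. By (ii) and the choice of $i$,
so do $f(x_i)$ and $f(y_i)$.

Consider the images under $f$ of the chain
$$
x_0,\ u_0,\ u_i,\ x_i,\ y_i,\ v_i,\ v_0,\ y_0 .
$$
All their cursors lie within $4r+2Kl\le3Kl$ of $z$. The first, third, fifth and
seventh links have length at most $2Kl$ in $G'$. The other three links join points
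with the same lamps on $Z$. By (ii), the two ends of the chain have the same lamps
outside $Z$. Erasing the lamps outside $Z$ and using (d), we get
$$
d_{W'}(f(x_0),f(y_0))\le 4\cdot2CKl+3\cdot6Kl\le26CKl .
$$
On the other hand $d(x_0,y_0)=|a^q|\ge q/C$, so
$$
d_{W'}(f(x_0),f(y_0))\ge \frac{q}{C^2K}-K=28CKl-K .
$$
This is a contradiction.

It follows that $d(\beta(u),\beta(ua^j))\le 2r+4Kl$ for all $j\ge0$. Since $u$ is
arbitrary, the same bound holds for negative $j$.

\begin{proposition}
Let $G$ and $G'$ be lamp extensions of $B$ and $B'$. For each $K$ there is $K'$
with the following property. For every $K$-quasi-isometry $f:G\to G'$ there is a
$K'$-quasi-isometry $\bar f:B\to B'$ such that
$$
d(p'f(u),\bar fp(u))\le K'\qquad\mbox{for all } u\in G .
$$
\end{proposition}
{\bf Proof.}
Let $p(u)=p(v)$. Let $Z_u$ and $Z_v$ be the balls of radius $C_1+r_1$ about
$\beta(u)$ and $\beta(v)$. By Lemma 4, the lamps of $f(ua^i)$ outside $Z_u$ do not
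depend on $i$, and neither do the lamps of $f(va^i)$ outside $Z_v$.

Suppose that $Z_u$ and $Z_v$ are disjoint. Since $N$ is abelian,
$d(ua^i,va^i)=d(u,v)$. Then (\ref{carry}) with $Z=Z_u$ gives
$$
d_{W'}(f(u),f(ua^i))\le 2C(Kd(u,v)+K)+C_1
$$
for all $i$, which is impossible. So $d(\beta(u),\beta(v))\le2(C_1+r_1)$.

Define $\bar f(x)=\beta(u)$, where $u$ is any chosen point of $p^{-1}(x)$. By (a)
and the bound just proved, $\bar f$ is coarsely Lipschitz. The same construction,
applied to the quasi-inverse of $f$, gives a coarsely Lipschitz quasi-inverse of
$\bar f$. No constant depends on $f$.

\medskip
Recall that a subset $\Lambda$ of a group is an {\it approximate subgroup} if it is
symmetric, contains $1$, and $\Lambda^2$ is covered by finitely many left
translates of $\Lambda$. Besides Gromov's theorem on polynomial growth \cite{Gr}
and the Tits alternative, we need two known results.

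\begin{enumerate}
\item[(A)] (Machado \cite[Section 5]{Ma}, building on \cite{H} and \cite{MW}.) Let
$\Gamma$ be a countable amenable group generated by an approximate subgroup
$\Lambda$. Then there is a homomorphism $\rho$ from $\Gamma$ to a locally compact
group $L$ such that $\rho(\Gamma)$ is dense, $\rho(\Lambda)$ is relatively
compact, and the preimage of some neighbourhood of $1$ lies in a power of
$\Lambda$.
\item[(B)] (Losert \cite{L}.) A compactly generated locally compact group of
polynomial growth has a compact normal subgroup such that the quotient is a Lie
group.
\end{enumerate}

\begin{lemma}
Let $\Gamma$ be an amenable group with a finite symmetric generating set $T\ni1$,
and let $\Lambda\supset T$ be an approximate subgroup of $\Gamma$. Suppose that for
some $D$ the set $T^n$ is covered by $O(n^D)$ left translates of $\Lambda$. Then
$\Gamma$ has a normal subgroup $\Gamma_1$, contained in a power of $\Lambda$, such
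that $\Gamma/\Gamma_1$ is virtually solvable.
\end{lemma}
{\bf Proof.}
Take $\rho:\Gamma\to L$ as in (A). A compact subset of $L$ is covered by finitely
many translates, by elements of $\rho(\Gamma)$, of any neighbourhood of $1$. So its
preimage lies in a power of $\Lambda$.

Choose $c$ with $\Lambda^2\subset T^c\Lambda$. Then
$\Lambda^n\subset T^{cn}\Lambda$, so $\Lambda^n$ is covered by $O(n^D)$ left
translates of $\Lambda^2$.

Let $V\supset\rho(T)$ be a compact symmetric neighbourhood of $1$. It generates
$L$, because $\rho(\Gamma)$ is dense. Choose $i$ with
$\rho^{-1}(V^2)\subset\Lambda^i$. By density $V$ lies in the closure of
$\rho(\Lambda^i)$, so $V^n$ lies in the closure of $\rho(\Lambda^{in})$. Thus $V^n$
is covered by $O(n^D)$ left translates of a fixed compact set, and $L$ has
polynomial growth.

Let $M$ be the compact normal subgroup given by (B), and put
$\Gamma_1=\rho^{-1}(M)$. It lies in a power of $\Lambda$, and $\Gamma/\Gamma_1$
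embeds in the Lie group $L/M$. Its intersection with the identity component is
amenable as an abstract group and is linear over $\R$ modulo a central subgroup. By
the Tits alternative this intersection is virtually solvable. The group of
components of $L/M$ is finitely generated and has polynomial growth, so it is
virtually nilpotent. Hence $\Gamma/\Gamma_1$ is virtually solvable.

\begin{theorem}
Let $H$ be a finitely generated group quasi-isometric to a tower, for example to a
free solvable group or to $\z\wr(\z\wr(\dots\wr\z))$. Then $H$ is elementary
amenable.

If the tower has height $2$, as $\z\wr\z$ and the free metabelian groups do, then
$H$ has a locally virtually nilpotent normal subgroup with virtually solvable
quotient.
\end{theorem}
{\bf Proof.}
Let the tower be $G=G_k\to\dots\to G_1$, put $G_0=1$, and let $p_j:G\to G_j$ be the
projections. The group $G$ is virtually solvable, so $H$ is amenable. Fix a
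quasi-isometry $f:H\to G$ with quasi-inverse $g$. For $0\le j\le k$ and
$x,y,h\in H$ put
$$
d_j(x,y)=d(p_jf(x),p_jf(y)),\qquad
\ell_j(h)=\sup_{x\in H}d_j(x,xh).
$$
The function $\ell_j$ is finite and subadditive, and $\ell_j(h^{-1})=\ell_j(h)$.

The maps $u\mapsto f(wg(u))$, $w\in H$, are quasi-isometries of $G$ with common
constants. Applying Proposition 1 repeatedly, we see that they induce
quasi-isometries of each $G_j$, again with common constants. Hence there is $C_2$
with $d_j(wx,wy)\le C_2d_j(x,y)+C_2$ for all $w,x,y\in H$. In other words,
\begin{equation}\label{ell}
d_j(x,y)\le\ell_j(x^{-1}y)\le C_2d_j(x,y)+C_2 .
\end{equation}

We prove by descending induction on $j$ that every subgroup of $H$ on which
$\ell_j$ is bounded is elementary amenable. For $j=k$ such a subgroup is finite.
For $j=0$ the statement applies to $H$ itself.

Assume the statement for some $j\ge1$, and let $\Gamma\le H$ be a subgroup on which
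$\ell_{j-1}$ is bounded. Elementary amenability is preserved by directed unions, so
we may suppose that $\Gamma$ has a finite symmetric generating set $T\ni 1$.

Let $N$ be the kernel of $G_j\to G_{j-1}$. It is abelian if $j\ge2$ and virtually
nilpotent if $j=1$. The set $p_{j-1}f(\Gamma)$ is finite, so there is a finite set
$E\subset G_j$ such that for $x\in\Gamma$ we can write
$$
p_jf(x)=\nu(x)e(x),\qquad \nu(x)\in N,\quad e(x)\in E .
$$
Since $d_j(x,xt)\le\ell_j(t)$, the elements $\nu(x)^{-1}\nu(xt)$, for $x\in\Gamma$
and $t\in T$, form a finite subset of $N$. This subset generates a group of
polynomial growth. Therefore $p_jf(T^n)$ has $O(n^D)$ points for some $D$.

Choose $C_3\ge C_2$ with $\ell_j\le C_3$ on $T$, and put
$$
\Lambda=\{x\in\Gamma:\ \ell_j(x)\le C_3\}.
$$
By (\ref{ell}), if $x,y\in\Gamma$ and $p_jf(x)=p_jf(y)$, then $y\in x\Lambda$. So a
subset of $\Gamma$ whose image under $p_jf$ has $s$ points is covered by $s$ left
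translates of $\Lambda$. The image of $\Lambda^2$ is bounded, hence finite, so
$\Lambda$ is an approximate subgroup. Also $T^n$ is covered by $O(n^D)$ left
translates of $\Lambda$.

Lemma 5 now gives a normal subgroup $\Gamma_1$ of $\Gamma$, on which $\ell_j$ is
bounded, such that $\Gamma/\Gamma_1$ is virtually solvable. By the induction
hypothesis $\Gamma_1$ is elementary amenable, and hence so is $\Gamma$. This proves
the first assertion.

Let $k=2$. The argument above with $j=1$ and $\Gamma=H$ gives a normal subgroup
$H_1$, on which $\ell_1$ is bounded, with $H/H_1$ virtually solvable. Apply the
same argument with $j=2$ to a finitely generated subgroup $\Gamma\le H_1$. Now
$\Lambda$ is finite, so $\Gamma$ has polynomial growth and is virtually nilpotent.

\begin{rem}
Let $G=F/[R,R]$, where $F$ is free of finite rank and $R\ne1$ is a normal subgroup
of infinite index. Then $G$ is bi-Lipschitz equivalent to a group which is neither
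virtually solvable nor virtually torsion-free. In particular, this holds for every
non-abelian free solvable group of finite rank.
\end{rem}
{\bf Proof.}
As in \cite{D}, we hide finite lamps inside infinite cyclic ones. Let $B=F/R$, let
$A$ be the alternating group of degree 5, and put
$$
H=\Bigl(\bigoplus_BA\Bigr)\rtimes G ,
$$
where $G$ permutes the summands through $B$. A subgroup of finite index in $H$
contains one of the summands together with all but finitely many of the others. So
it is neither solvable nor torsion-free.

Let $X$ be the Cayley graph of $B$ with respect to a basis of $F$. Since
$H_1(X)=R/[R,R]$, the elements of $G$ are the integer 1-chains $\theta$ on $X$
whose boundary is $x-1$ for some vertex $x$, the cursor. A generator adds to
$\theta$ an oriented edge starting at the c
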